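\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\FF}{\mathcal F}
\newcommand{\UU}{\mathcal U}
\newcommand{\LL}{\mathcal L}
\newcommand{\G}{\mathcal G}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\KL}{\mathrm{KL}}

\title{Universality thresholds for random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
How dense must the random graph $\G(n,p)$ be in order to contain all graphs of maximum degree $\Delta$ at once? This problem goes back to work of Alon, Capalbo, Kohayakawa, R\"odl, Ruci\'nski and Szemer\'edi from 2000. We solve it for almost spanning graphs by showing that the threshold has order $n^{-2/(\Delta+1)}$. For spanning graphs we obtain the same answer up to a polylogarithmic factor, which proves a conjecture of Ferber, Kronenberg and Luh up to such a factor. More generally, we show that the exponent of the universality threshold for bounded degree graphs is governed by the $1$-density. Our main tool resembles the domination estimate of Buci\'c, Dragani\'c and Sudakov for disjoint stars, but applies to arbitrary families of sets.
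\end{abstract}

\section{Introduction}

One of the oldest questions about the random graph $\G(n,p)$ is when it contains a given graph. For graphs of bounded degree this is now well understood. Johansson, Kahn and Vu \cite{JKV} showed that a $K_{\Delta+1}$-factor appears at
\[
p^*=n^{-2/(\Delta+1)}(\log n)^{1/\binom{\Delta+1}{2}}.
\]
Following work of Ferber, Luh and Nguyen \cite{FLN} on almost spanning graphs, Frankston, Kahn, Narayanan and Park \cite{FKNP} proved that every single $n$-vertex graph of maximum degree $\Delta$ appears by this density, up to a constant factor.

Much less is known if we ask for all of these graphs in the same sample. A graph is \emph{$\HH$-universal} if it contains every member of the family $\HH$ as a subgraph. Let $\HH(n,\Delta)$ be the family of graphs with at most $n$ vertices and maximum degree at most $\Delta$. Ferber, Kronenberg and Luh \cite{FKL} conjectured that $p\ge Cp^*$ already makes $\G(n,p)$ universal for $\HH(n,\Delta)$, and proved this for $\Delta=2$. For larger $\Delta$ the problem has developed as follows.
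\begin{enumerate}[label=(\roman*)]
\item Alon, Capalbo, Kohayakawa, R\"odl, Ruci\'nski and Szemer\'edi \cite{ACKRRS} proved that $p\ge C(\log n/n)^{1/\Delta}$ gives $\HH((1-\eps)n,\Delta)$-universality. Dellamonica, Kohayakawa, R\"odl and Ruci\'nski \cite{DKRR} extended this to spanning graphs.
\item Conlon, Ferber, Nenadov and \v{S}kori\'c \cite{CFNS} improved the exponent to $1/(\Delta-1)$ for almost spanning graphs. Ferber and Nenadov \cite{FN} improved it to $1/(\Delta-1/2)$ for spanning graphs.
\item Two very recent preprints \cite{CPP,UC} combine hypergraph containers with the method of Park and Pham \cite{PP}. The main theorem of \cite{UC} gives spanning universality for bounded degree graphs $H$ once $p$ is sufficiently far above $n^{-1/m_2(H)}$, where $m_2$ is the $2$-density. For $\HH(n,\Delta)$ this corresponds to the exponent $2/(\Delta+2)$.
\end{enumerate}
We reach the conjectured exponent $2/(\Delta+1)$ for every $\Delta$.

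\begin{thm}\label{thm:main}
For all $\Delta\ge2$ and $0<\eps<1$ there are $C,c>0$ such that the following hold with high probability.
\begin{enumerate}[label=(\alph*)]
\item If $p\ge Cn^{-2/(\Delta+1)}$, then $\G(n,p)$ is $\HH((1-\eps)n,\Delta)$-universal.
\item If $p\ge Cn^{-2/(\Delta+1)}\log^4 n$, then $\G(n,p)$ is $\HH(n,\Delta)$-universal.
\item If $p\ge Cp^*$, then $\G(n,p)$ contains every $H\in\HH(n,\Delta)$ in which at least $n^{1-c}$ vertices lie in no copy of $K_{\Delta+1}$.
\end{enumerate}
\end{thm}

Part (a) is best possible up to the value of $C$, so it determines the threshold for almost spanning universality. Part (b) is best possible up to the power of the logarithm. We do not prove the conjecture of \cite{FKL} with its exact power of the logarithm. By (c), the only graphs still in question consist almost entirely of disjoint cliques.

Behind Theorem \ref{thm:main} is a more general statement. The \emph{$1$-density} $m_1(H)$ is the maximum of $e(F)/(v(F)-1)$ over subgraphs $F\subseteq H$ with at least two vertices. It is argued in \cite{UC} that this, rather than the larger $2$-density, should be the correct parameter for universality. We confirm this. Let $\HH(n,\Delta,d)$ consist of the graphs $H\in\HH(n,\Delta)$ with $m_1(H)\le d$.

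\begin{thm}\label{thm:density}
For all $\Delta\ge2$, $d\ge1$ and $0<\eps<1$ there is $C$ such that the following hold with high probability.
\begin{enumerate}[label=(\alph*)]
\item If $p\ge Cn^{-1/d}\log^4n$, then $\G(n,p)$ is $\HH((1-\eps)n,\Delta,d)$-universal.
\item If $p\ge n^{-1/d+\eps}$, then $\G(n,p)$ is $\HH(n,\Delta,d)$-universal.
\end{enumerate}
\end{thm}

\subsection{Domination}

Our main tool resembles an estimate in the approach of Buci\'c, Dragani\'c and Sudakov \cite{BDS} to universality for graphs with a given number of edges. They consider a set $R$ of $r$ vertices and $t$ further disjoint sets $S_1,\dots,S_t$ of size $s$, and ask for a vertex of $R$ joined to all of some $S_i$. There are $rt$ edge-disjoint stars which would do, so this \emph{domination} fails with probability only $(1-p^s)^{rt}$. The number of alternatives appears in the exponent, and the estimate therefore survives a union bound over everything that the embedded graph can dictate. They then pass from almost spanning to spanning graphs by giving a few vertices of the host full degree.

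At our densities a typical set of $\Delta$ vertices has no common neighbour, so stars are of no use. Instead we take the alternatives to be all copies of $H$. These overlap heavily, and we need a way to count how many genuinely different alternatives they provide.

Let $\FF$ be a family of non-empty subsets of a finite set $X$. A family $\UU$ of non-empty sets \emph{covers} $\FF$ if every member of $\FF$ contains a member of $\UU$. Put
\[
w_q(\UU)=\sum_{S\in\UU}q^{|S|}\qquad\text{and}\qquad \tau_q(\FF)=\min\{w_q(\UU):\UU\text{ covers }\FF\}.
\]
For the stars above, $\tau_q=rtq^s$. The next theorem says that the same exponential estimate holds for every family, at a polylogarithmic cost in the density.

\begin{thm}\label{thm:dom}
There is an absolute constant $K$ such that the following holds. Let $|X|=N\ge4$, let $M\ge1$ and let $Kq\log^3N\le p\le1$. If $\tau_q(\FF)>M$, then the probability that $X_p$ contains no member of $\FF$ is less than $e^{-M}$.
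\end{thm}

For $p\le1/2$ Harris's inequality shows that this probability is at least $e^{-2\tau_p(\FF)}$, so the form of the bound is right. For constant $M$ the theorem is a weak form of the Kahn--Kalai conjecture, proved by Park and Pham \cite{PP}. We need it with $M$ of order $n\log n$.

The proof uses the minimal fragments of \cite{PP}. It also uses an idea from the container theorem of Campos and Samotij \cite{CS}, that sets which are very unlikely to occur may be declared forbidden. The closest earlier combinations of containers and fragments are those in \cite{CPP,UC}. We do not rely on their results.

\medskip
\noindent\textbf{Notation.} We write $X_p$ for the random subset of $X$ containing each element independently with probability $p$. A set is \emph{$\FF$-free} if it contains no member of $\FF$. A family is \emph{$\ell$-bounded} if its members have size at most $\ell$. A set $S$ of edges is also viewed as a graph without isolated vertices, and $|S|$ is its number of edges. Logarithms are natural unless indicated, and whp means with probability tending to $1$. We often use that the union of independent random graphs of densities $p_1,p_2,\dots$ can be coupled to lie inside $\G(n,\sum p_i)$. Members of $\HH(n,\Delta)$ are padded with isolated vertices to have exactly $n$ vertices. Inessential floors and ceilings are omitted.

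\section{Lower bounds}

The lower bounds come from a standard count of copies of a single small graph.

\begin{lem}
Let $F$ be a fixed graph with $e(F)=d(v(F)-1)>0$ and let $\gamma>0$. If $p=o(n^{-1/d})$, then whp $\G(n,p)$ does not contain $\gamma n$ disjoint copies of $F$.
\end{lem}

\begin{proof}
The expected number of copies of $F$ is at most $n^{v(F)}p^{e(F)}=o(n)$. Apply Markov's inequality.
\end{proof}

Taking $F=K_{\Delta+1}$ shows that Theorem \ref{thm:main}(a) is optimal. The lemma also shows that the exponent in Theorem \ref{thm:density} is optimal whenever $d$ is the $1$-density of some graph of maximum degree at most $\Delta$.

\section{Domination for arbitrary families}

In this section we prove Theorem \ref{thm:dom}. Throughout, $|X|=N\ge4$ and $\Lambda=\lceil\log_2N\rceil\ge2$. We will use Janson's inequality in the following form.

\begin{lem}\label{lem:janson}
Let $A_i$ be non-empty subsets of $X$ with weights $z_i\ge0$. Put $Z=\sum_iz_i\mathbf 1[A_i\subseteq X_p]$ and $D=\sum z_iz_jp^{|A_i\cup A_j|}$, where the sum is over all ordered pairs $(i,j)$ with $A_i\cap A_j\ne\emptyset$. If $\E Z>0$, then
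\[
\PP[Z<\E Z/2]\le\exp\big(-(\E Z)^2/(8D)\big).
\]
\end{lem}

For unit weights this is \cite[Theorem 2.14]{JLR}. General weights follow by repeating sets, rescaling and taking limits. It quickly gives the theorem for families of small sets. A statement of this kind also appears in \cite{CS}.

\begin{lem}\label{lem:small}
If $\FF$ is $\Lambda$-bounded and $X_p$ is $\FF$-free with probability $e^{-h}$, then $\tau_{p/\Lambda^2}(\FF)\le32h$.
\end{lem}

\begin{proof}
We may assume $\FF\neq\emptyset$. Choose weights $y_A\ge0$, for $A\in\FF$, maximising $y=\sum_Ay_A$ subject to
\[
\sum_{A\supseteq S}y_A\le(p/\Lambda)^{|S|}\quad\text{for all non-empty }S\subseteq X.
\]
By maximality, the family $\UU$ of sets $S$ for which equality holds covers $\FF$. Each $A\in\FF$ satisfies $\sum_{\emptyset\ne S\subseteq A}\Lambda^{-|S|}\le e-1<2$. Hence
\[
w_{p/\Lambda^2}(\UU)=\sum_{S\in\UU}\Lambda^{-|S|}\sum_{A\supseteq S}y_A\le2y.
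\]
Now apply Lemma \ref{lem:janson} with $z_A=y_Ap^{-|A|}$. We have $\E Z=y$ and
\[
D=\sum_{A\cap B\ne\emptyset}y_Ay_Bp^{-|A\cap B|}\le\sum_Ay_A\sum_{\emptyset\ne S\subseteq A}p^{-|S|}(p/\Lambda)^{|S|}\le2y.
\]
Thus $e^{-h}\le e^{-y/16}$, and the lemma follows.
\end{proof}

The main step reduces the size of the sets. Fix $\theta\in(0,1)$, let $W_1,W_2,\dots$ be independent copies of $X_\theta$, and define
\[
h_t(\FF)=-\log\PP[W_1\cup\dots\cup W_t\text{ is }\FF\text{-free}].
\]

\begin{lem}\label{lem:shrink}
Let $\ell\ge\Lambda$, let $t\ge2$, and put $k=\lfloor\ell/\Lambda\rfloor$ and $\ell'=\ell-k$. For every $\ell$-bounded family $\FF$ there are an $\ell'$-bounded family $\FF'$ and a family $\LL$ such that $\FF'\cup\LL$ covers $\FF$ and
\[
h_{t-1}(\FF')+w_{\theta/256}(\LL)\le\Big(1+\frac{\Lambda}{t}\Big)h_t(\FF)+\frac5N.
\]
\end{lem}

\begin{proof}
We will fix a value $W$ for the first of the $t$ sets. It has to meet two demands: the other sets should still have a fair chance of keeping the union free, and $W$ should have few large fragments. For the first we would like to weight $W$ by its chance of survival. For the second we need a measure which changes little when we add elements to $W$. A small power of the survival probability serves both purposes.

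Let $\mu$ be the law of $X_\theta$, and put $Y=W_2\cup\dots\cup W_t$ and $h=h_t(\FF)$. Define
\[
g(W)=\PP[W\cup Y\text{ is }\FF\text{-free}],\qquad \nu(W)=\frac{\mu(W)g(W)^{1/\Lambda}}{Q},
\]
where $Q=\E_\mu g^{1/\Lambda}$. We first show that
\begin{equation}\label{eq:survive}
\E_\nu[-\log g]\le(1+\Lambda/t)h.
\end{equation}
Write $\KL$ for relative entropy. Condition $(W_1,\dots,W_t)$ on its union being $\FF$-free. The resulting law has relative entropy $h$ with respect to $\mu^t$, and each of its marginals is $\rho=e^hg\mu$. Relative entropy with respect to a product measure is at least the sum of the relative entropies of the marginals, so $\KL(\rho\|\mu)\le h/t$. Also $\E_\rho\log g=\KL(\rho\|\mu)-h\ge-h$. By Jensen's inequality,
\[
\log Q\ge\E_\rho\log\big(g^{1/\Lambda}\mu/\rho\big)=\tfrac1\Lambda\E_\rho\log g-\KL(\rho\|\mu)\ge-\frac h\Lambda-\frac ht.
\]
Together with $0\le\KL(\nu\|\mu)=\frac1\Lambda\E_\nu\log g-\log Q$, this gives \eqref{eq:survive}.

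Now let $W$ satisfy $g(W)>0$, so that in particular $W$ is $\FF$-free. Define
\[
\FF'(W)=\big\{S\subseteq X:\ 1\le|S|\le\ell'\ \text{ and }\ g(W\cup S)\le N^{-2|S|}g(W)\big\}.
\]
Forbidding these sets costs very little. Indeed, the probability that $S\subseteq Y$ and $W\cup Y$ is $\FF$-free equals $\PP[S\subseteq Y]\,g(W\cup S)$. Since $\sum_{S\ne\emptyset}N^{-2|S|}\le2/N$, the set $Y$ is $\FF'(W)$-free with probability at least $(1-2/N)g(W)$. Hence
\begin{equation}\label{eq:forbid}
h_{t-1}(\FF'(W))\le-\log g(W)+4/N.
\end{equation}

A \emph{fragment} of $W$ is an inclusion-minimal set $T$ such that $W\cup T$ is not $\FF$-free. Fragments are non-empty and disjoint from $W$. By minimality, every member of $\FF$ inside $W\cup T$ contains $T$, so $|T|\le\ell$. Every member of $\FF$ contains a fragment. Let $\LL(W)$ be the family of fragments which contain no member of $\FF'(W)$. Then $\FF'(W)\cup\LL(W)$ covers $\FF$. A fragment of size at most $\ell'$ has $g(W\cup T)=0$ and so lies in $\FF'(W)$. Thus all members of $\LL(W)$ have size greater than $\ell'$.

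Split each $T\in\LL(W)$ into the set $T'$ of its first $\ell'$ elements, in some fixed order of $X$, and a remainder $O$ with $1\le|O|\le k$. Since $T'\notin\FF'(W)$ and $N^{1/\Lambda}\le2$, we have
\[
\nu(W\cup T')\ge\theta^{\ell'}N^{-2\ell'/\Lambda}\nu(W)\ge(\theta/4)^{\ell'}\nu(W).
\]
The map $(W,T)\mapsto(W\cup T',O)$ is at most $2^\ell$-to-one. To see this, fix any member of $\FF$ inside $W\cup T'\cup O$. It contains $T'$, and $T'$ determines $W$ and $T$. There are at most $N^k\le2^\ell$ possibilities for $O$. Summing over all pairs $(W,T)$ we obtain
\[
\E_\nu|\LL(W)|\le(4/\theta)^{\ell'}4^{\ell}\le(64/\theta)^{\ell'},
\]
where we used $\ell\le2\ell'$. It follows that
\begin{equation}\label{eq:large}
\E_\nu\,w_{\theta/256}(\LL(W))\le4^{-\ell'}\le2^{-\ell}\le1/N.
\end{equation}
By \eqref{eq:survive}, \eqref{eq:forbid} and \eqref{eq:large}, the required inequality holds on average over $W\sim\nu$. So it holds for some $W$.
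\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dom}]
Suppose that $X_p$ is $\FF$-free with probability at least $e^{-M}$. Put $t=4\Lambda^3$ and $\theta=p/t$, so that $h_t(\FF)\le M$. Starting with $\ell=N$, apply Lemma \ref{lem:shrink} repeatedly, each time replacing $(\FF,\ell,t)$ by $(\FF',\ell',t-1)$, until $\ell<\Lambda$.

Each step multiplies $\ell$ by at most $1-1/(2\Lambda)$. So there are at most $2\Lambda^2$ steps, and $t\ge2\Lambda^3$ throughout. We end with a $\Lambda$-bounded family $\FF^*$, a number $t^*\ge2\Lambda^3$ and the union $\LL^*$ of all the families $\LL$. The family $\FF^*\cup\LL^*$ covers $\FF$, and
\[
h_{t^*}(\FF^*)+w_{\theta/256}(\LL^*)\le\Big(1+\frac1{2\Lambda^2}\Big)^{2\Lambda^2}\Big(M+\frac{10\Lambda^2}{N}\Big)=O(M).
\]
The union of $t^*$ copies of $X_\theta$ has density at least $1-e^{-p/2}\ge p/3$. Applying Lemma \ref{lem:small} to $\FF^*$, we get $\tau_{\theta/256}(\FF)\le K'M$ for an absolute constant $K'\ge1$. Covers consist of non-empty sets, so dividing the parameter by $K'$ divides their weight by at least $K'$. Hence $\tau_q(\FF)\le M$ for all $q\le p/(1024K'\Lambda^3)$. For large $K$ this contradicts the assumption.
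\end{proof}

\section{Upper bounds}

There are at most $n^{\Delta n}$ graphs in $\HH(n,\Delta)$, so we want to apply Theorem \ref{thm:dom} with $M$ of order $n\log n$. This cannot be done directly for spanning graphs, since the edges at a single vertex form a cheap cover. We show that concentration of weight on a few vertices is the only obstacle. In \cite{BDS} one is free to give some host vertices full degree. Here we instead hide the bad vertices inside a small part of $H$, which is embedded in advance into another random graph.

Let $H$ be an $n$-vertex graph and let $V_0\subseteq V(H)$. The \emph{boundary} $\partial V_0$ consists of the vertices of $V_0$ with a neighbour outside $V_0$. Let $H'$ be obtained from $H$ by deleting the edges inside $V_0$. For a connected subgraph $F\subseteq H'$, put $f(F)=|V(F)\setminus V_0|$ if $F$ meets $V_0$, and $f(F)=v(F)-1$ otherwise.

\begin{defn}
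The set $V_0$ is \emph{$q$-safe} if $|V_0|\le n/2$ and $q^{e(F)}\ge n^{-f(F)}$ for every connected subgraph $F\subseteq H'$ with at least one edge.
\end{defn}

Note that if $m_1(H)\le d$, then any union of components of $H$ with at most $n/2$ vertices is $n^{-1/d}$-safe.

We use the local lemma for random bijections \cite{ES,LS}, which reads as follows. Consider events $E$, each of which prescribes some values of a uniformly random bijection. Say that two events \emph{conflict} if they cannot hold together. If there are numbers $x_E\in[0,1)$ with $\PP[E]\le x_E\prod(1-x_{E'})$, where the product is over all $E'$ conflicting with $E$, then some bijection avoids all the events.

\begin{lem}\label{lem:lll}
Let $H\in\HH(n,\Delta)$, let $V_0$ be $q$-safe and let $\varphi_0:V_0\to[n]$ be injective. Put $q'=250\Delta^3q$. Let $\UU$ be a family of non-empty sets of edges of $K_n$ such that
\begin{equation}\label{eq:light}
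\sum_{S\in\UU:\ y\in V(S)}(q')^{|S|}\le\frac18
\end{equation}
for every $y\in[n]\setminus\varphi_0(V_0\setminus\partial V_0)$. Then $\varphi_0$ extends to a bijection $\varphi:V(H)\to[n]$ such that $\varphi(E(H'))$ is $\UU$-free.
\end{lem}

\begin{proof}
Call the vertices of $V_0$ and of $\varphi_0(V_0)$ \emph{fixed}, and all other vertices \emph{open}. Let $\varphi$ be a uniformly random extension of $\varphi_0$. A \emph{placement} of $S\in\UU$ is an embedding $\psi$ of $S$ into $H'$ which agrees with $\varphi_0^{-1}$ on fixed vertices and sends open vertices to open vertices. Let $E_\psi$ be the event that $\varphi(\psi(y))=y$ for all $y\in V(S)$. We need to avoid all these events.

If $S$ has a placement, then it has $j\ge1$ open vertices, and all of its vertices satisfy \eqref{eq:light}. Put $x_\psi=2^j\PP[E_\psi]$. Since $m=n-|V_0|\ge n/2$, we have
\[
x_\psi=2^j(m-j)!/m!\le(2e/m)^j\le(11/n)^j.
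\]

We bound the sum of these numbers one component of $S$ at a time. Let $q_1=121\Delta^2q$, so that $q'\ge2\Delta q_1$. Let $C$ be a component of $S$ with $j_C$ open vertices, and note that $j_C\le2e(C)$.
\begin{itemize}
\item If $C$ has a fixed vertex, then it can be placed in at most $\Delta^{j_C}$ ways. By safety it contributes a factor of at most $(11\Delta/n)^{j_C}\le q_1^{e(C)}$.
\item If $C$ has no fixed vertex, then it can be placed in at most $\Delta^{j_C}$ ways once the image of one vertex is prescribed. By safety it then contributes at most $(11\Delta/n)^{j_C}\le q_1^{e(C)}/n$. With no image prescribed it contributes at most $q_1^{e(C)}$.
\end{itemize}
In particular, the sum of $x_\psi$ over all placements of $S$ is at most $q_1^{|S|}$. By \eqref{eq:light}, the sum of $x_\psi$ over all events involving a given open $y\in[n]$ is at most $1/8$.

Now fix an open vertex $u\in V(H)$ and consider placements with $u=\psi(y)$ for some $y$. Those in which the component of $y$ has no fixed vertex contribute at most
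\[
\sum_{y\text{ open}}\ \sum_{S\in\UU:\ y\in V(S)}q_1^{|S|}/n\le1/8.
\]
In every other placement, $S$ contains a fixed vertex $z\in\varphi_0(\partial V_0)$ whose preimage is at some distance $i$ from $u$, with $1\le i\le|S|$. Given $i$, there are at most $\Delta^i$ choices for $z$. By \eqref{eq:light}, the sets $S$ containing $z$ with $|S|\ge i$ contribute at most $(2\Delta)^{-i}/8$. Summing over $i$ gives at most $1/8$.

So at every open vertex, on either side, the numbers $x_\psi$ add up to at most $1/4$. Conflicting events share an open vertex on one of the two sides. The product in the local lemma is therefore at least $(3/4)^{2j}\ge2^{-j}$, as required.
\end{proof}

We can now state the lemma which both regimes rely on. Say that a graph $G_0$ on $[n]$ \emph{$(q,b)$-shelters} $H$ if for every $B\subseteq[n]$ with $|B|\le b$ there are a $q$-safe set $V_0\subseteq V(H)$ and an embedding $\varphi_0$ of $H[V_0]$ into $G_0$ such that $B\subseteq\varphi_0(V_0\setminus\partial V_0)$.

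\begin{lem}\label{lem:shelter}
For every $\Delta$ there is $C$ such that the following holds. Let $1\le b\le n$ and $Cq(n/b)\log^4n\le p\le1$, and let $G_0$ be a graph on $[n]$. Then with probability at least $1-n^{-\Delta n}$ the graph $G_0\cup\G(n,p)$ contains every $H\in\HH(n,\Delta)$ which is $(q,b)$-sheltered by $G_0$.
\end{lem}

\begin{proof}
Put $M=2\Delta n\log n$. It is enough to show that each such $H$ is missing with probability less than $e^{-M}$. Let $\FF$ consist of the sets $\varphi(E(H))\setminus E(G_0)$, where $\varphi$ ranges over the bijections $V(H)\to[n]$. If $\emptyset\in\FF$ there is nothing to prove.

Let $q'=250\Delta^3q$ and $q''=16(M/b)q'$. For large $C$ we have $p\ge Kq''\log^3\binom n2$. By Theorem \ref{thm:dom} it remains to show that $\tau_{q''}(\FF)>M$. Suppose instead that $\UU$ covers $\FF$ and $w_{q''}(\UU)\le M$. Let $B$ be the set of vertices violating \eqref{eq:light}. Since $|V(S)|\le2^{|S|}$,
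\[
\frac{|B|}8\le\sum_{S\in\UU}|V(S)|(q')^{|S|}\le w_{2q'}(\UU)\le\frac{b}{8M}\,w_{q''}(\UU)\le\frac b8.
\]
Take $V_0$ and $\varphi_0$ for this set $B$. Lemma \ref{lem:lll} gives an extension $\varphi$ for which $\varphi(E(H'))$ is $\UU$-free. But $\varphi(E(H'))$ contains the member $\varphi(E(H))\setminus E(G_0)$ of $\FF$, a contradiction.
\end{proof}

\subsection{The first regime}

We begin with graphs which have many tiny components. Here $V_0$ can be taken to have empty boundary, and we lose only logarithmic factors.

\begin{proof}[Proof of Theorem \ref{thm:density}(a)]
We may assume $\eps\le1/2$. After padding, $H$ has at least $\eps n$ isolated vertices. Mapping $|B|$ of them onto $B$ shows that the empty graph $(n^{-1/d},\eps n)$-shelters $H$. Apply Lemma \ref{lem:shelter}.
\end{proof}

For the rest of the paper put $r=\Delta+1$. Every copy of $K_r$ in a graph $H\in\HH(n,\Delta)$ is a component. Also $m_1(H)\le r/2$, because a subgraph with $v$ vertices has at most $\min\{\binom v2,\Delta v/2\}\le r(v-1)/2$ edges.

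We use the theorem of Johansson, Kahn and Vu \cite{JKV} in the following form (see also \cite{Heckel,Kahn,Riordan}). For $r\ge3$ there is $C$ such that if $p\ge Cp^*$, then whp $\G(n,p)$ contains $\lfloor n/r\rfloor$ disjoint copies of $K_r$.

\begin{lem}\label{lem:cliques}
There is $C=C(\Delta)$ such that if $p\ge Cn^{-2/r}\log^4n$, then whp $\G(n,p)$ contains every $H\in\HH(n,\Delta)$ with at least $n/2$ vertices in copies of $K_r$.
\end{lem}

\begin{proof}
Let $G_0\sim\G(n,p/2)$. It contains the union of $\log^2n$ independent copies of $\G(n,n^{-2/r}\log n)$. So if $|J|<r$ and $r$ divides $n-|J|$, then $G_0-J$ fails to have a $K_r$-factor with probability at most $2^{-\log^2n}$. Whp there is no failure for any such $J$.

Given $B$ with $|B|\le n/(2r)$, choose such a set $J$ disjoint from $B$, and take the cliques of a factor of $G_0-J$ which meet $B$. Map clique components of $H$ onto them. This shows that $G_0$ $(n^{-2/r},n/(2r))$-shelters $H$. Apply Lemma \ref{lem:shelter} to a second copy of $\G(n,p/2)$.
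\end{proof}

\subsection{The second regime}

For general $H$ the set $V_0$ has a boundary, and we use a polynomial amount of room to deal with it. We first show that a random graph can cover any small set by copies of a fixed graph, keeping the far vertices of each copy outside the set. Nested families of exceptional vertices, as in the proof below, are a familiar device in this area; see for instance \cite{Nenadov}.

\begin{lem}\label{lem:cover}
Let $0<\beta<1/d$ and $p_0=n^{-1/d+\beta}$. Let $P$ be a fixed connected graph with a root $x$, in which every subgraph $F$ has $e(F)\le d(v(F)-1)$. Let $\partial$ be a set of vertices of $P$ at distance at least $1/\beta$ from $x$. Then whp $G_0\sim\G(n,p_0)$ has the following property. Every set $B$ with $|B|\le n^{1-\beta}$ can be covered by at most $|B|$ disjoint copies of $P$, none of which has a vertex of $\partial$ in $B$.
\end{lem}

\begin{proof}
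We may assume that $s=v(P)\ge2$. Put $\lambda=n^{s-1}p_0^{e(P)}$. A subgraph $F\subseteq P$ with $\kappa$ components has at most $d(v(F)-\kappa)$ edges, so
\begin{equation}\label{eq:room}
n^{v(F)-\kappa}p_0^{e(F)}\ge n^{\beta e(F)}.
\end{equation}
Partition $[n]$ into $k=\lceil3/\beta\rceil$ parts $Y_1,\dots,Y_k$ of nearly equal size. We claim that the following hold whp, for some constant $c>0$.
\begin{enumerate}[label=(\roman*)]
\item Let $j\le k$ and $\emptyset\ne A\subseteq U\subseteq[n]$, where $|U|\le sn^{1-\beta}$ and $|U|\le n^{\beta/2}|A|$. Then at least $c|A|\lambda$ embeddings of $P$ send $x$ into $A$ and all other vertices into $Y_j\setminus U$.
\item For all $u\in\partial$ and $y,z\in[n]$, at most $\lambda n^{-1+\beta/2}$ embeddings of $P$ send $x$ to $y$ and $u$ to $z$.
\end{enumerate}

For (i), fix $j,A,U$ and apply Lemma \ref{lem:janson} to the number $Z$ of such embeddings. We have $\E Z=\Omega(|A|\lambda)$. Consider pairs of embeddings whose common edges form a copy of a non-empty graph $F\subseteq P$. If this copy meets $A$, then it contains the root of both embeddings. Such pairs contribute
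\[
O\big(|A|\lambda^2/(n^{v(F)-1}p_0^{e(F)})\big)
\]
to $D$. The remaining pairs contribute $O\big(|A|^2\lambda^2/(n^{v(F)}p_0^{e(F)})\big)$. By \eqref{eq:room} both quantities are $O(|A|\lambda^2n^{-\beta})$. So $Z<\E Z/2$ has probability $\exp(-\Omega(|A|n^\beta))$. There are only $\exp(O(|A|n^{\beta/2}\log n))$ choices for $j,A,U$ with $|A|$ given, and (i) follows.

For (ii), let $J\subseteq V(P)$ contain $x$ and $u$. Either $P[J]$ is disconnected, or it has at least $1/\beta$ edges. In both cases \eqref{eq:room} gives $n^{|J|-1}p_0^{e(J)}\ge n$, that is,
\begin{equation}\label{eq:ext}
n^{s-|J|}p_0^{e(P)-e(J)}\le\lambda/n.
\end{equation}
Let $Z$ count the embeddings in (ii), and let $t=\lceil6/\beta\rceil$. Expand $\E Z^t$ as a sum over $t$-tuples of embeddings, chosen one after another. For each of them there are $O(1)$ ways to choose the set $J$ of vertices sent to $y$, $z$ or previously used vertices, together with their images. All edges not inside $J$ are new. So \eqref{eq:ext} gives $\E Z^t=O((\lambda/n)^t)$. By Markov's inequality (ii) fails for given $u,y,z$ with probability $O(n^{-3})$, which proves the claim.

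Assume (i) and (ii), and let $B$ be given. Call a copy of $P$ \emph{good} if it has no vertex of $\partial$ in $B$. By (ii), at most $s|A||B|\lambda n^{-1+\beta/2}=o(|A|\lambda)$ of the embeddings in (i) are not good. So at least one of them is good.

Put $B_1=B$. Given $B_j$, let $\mathcal P_j$ be a maximal family of disjoint good copies with the root in $B_j$ and the other vertices in $Y_j\setminus B_j$. Let $B_{j+1}$ consist of the vertices of $B_j$ which are not roots of these copies. The set $U=B_j\cup V(\mathcal P_j)$ has at most $s|B_j|$ vertices. By maximality, (i) cannot be applicable to $U$ and $A=B_{j+1}$. Hence
\[
|B_{j+1}|\le sn^{-\beta/2}|B_j|\le n^{-\beta/3}|B_j|.
\]
It follows that $B_{k+1}=\emptyset$. So every vertex of $B$ is the root of exactly one copy in $\mathcal P_1\cup\dots\cup\mathcal P_k$.

Go through the families in the order $\mathcal P_k,\dots,\mathcal P_1$, and keep a copy if its root does not lie in a copy kept earlier. The kept copies cover $B$, and there are at most $|B|$ of them. To see that they are disjoint, consider kept copies from $\mathcal P_j$ and $\mathcal P_i$ with $j<i$. The root of the first is not in the second, by our rule. The other vertices of the first lie in $Y_j\setminus B_j$, whereas the second lies in $Y_i\cup B_i\subseteq Y_i\cup B_j$.
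\end{proof}

It remains to find suitable pieces of $H$. A ball need not be safe, because some vertices outside it may send many edges into it. We correct this by passing to a closure, in the manner of Shelah and Spencer \cite{SS}.

\begin{proof}[Proof of Theorem \ref{thm:density}(b)]
We may assume that $\eps\le1/(2d)$ and $p=n^{-1/d+\eps}$. Put
\[
\beta=\eps/4,\qquad \alpha_1=1/d-\beta,\qquad \alpha=1/d-2\beta,
\]
\[
R=\lceil1/\beta\rceil,\qquad s=\lceil\Delta^{R+1}/\beta\rceil,\qquad L=\lceil2s/\beta\rceil.
\]
Let $G_0\sim\G(n,n^{-\alpha_1})$. Whp the conclusion of Lemma \ref{lem:cover} holds for all of the boundedly many admissible triples $(P,x,\partial)$ with $v(P)\le s$. We show that $G_0$ then $(n^{-\alpha},n^{1-\beta})$-shelters every $H\in\HH(n,\Delta,d)$. This suffices by Lemma \ref{lem:shelter}, since $n^{-\alpha_1}+Cn^{-\alpha+\beta}\log^4n\le p$ for large $n$.

For $x\in V(H)$, let the \emph{piece} $P_x$ minimise $|P|-\alpha_1e(P)$ among all vertex sets $P$ containing the ball of radius $R$ around $x$. Every vertex set satisfies $|P|-\alpha_1e(P)\ge(1-\alpha_1d)|P|\ge\beta|P|$, and the ball has at most $\Delta^{R+1}$ vertices. Hence $|P_x|\le s$. Moreover $H[P_x]$ is connected, since deleting a component disjoint from the ball would decrease the objective. All vertices of $\partial P_x$ are at distance at least $R$ from $x$.

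As $H$ has bounded degree, we can choose $\Omega(n)$ pieces at pairwise distance at least $L$. By the pigeonhole principle, at least $n^{1-\beta}$ of them have isomorphic triples $(H[P_x],x,\partial P_x)$. Given $B$ with $|B|\le n^{1-\beta}$, map some of these pieces onto the copies provided by Lemma \ref{lem:cover}, and let $V_0$ be the union of the pieces used. This gives an embedding $\varphi_0$ of $H[V_0]$ into $G_0$ with $B\subseteq\varphi_0(V_0\setminus\partial V_0)$.

Finally we check that $V_0$ is $n^{-\alpha}$-safe. Clearly $|V_0|\le n/2$. Let $F\subseteq H'$ be connected, let $f=f(F)$, and suppose that $F$ meets exactly $j$ of the pieces in $V_0$. We need $\alpha e(F)\le f$.
\begin{itemize}
\item If $j=0$, then $e(F)\le df$, and we are done.
\item If $j=1$, let $P$ be the piece. Adding the $f$ vertices of $V(F)\setminus V_0$ to $P$ adds at least $e(F)$ edges. The minimality of $P$ gives $\alpha_1e(F)\le f$.
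\item If $j\ge2$, then $F$ contains a path from each of these pieces to another one. So it has at least $L/2-1\ge L/3$ vertices outside $V_0$ at distance less than $L/2$ from each of them, and these sets are disjoint. Thus $f\ge jL/3$, and
\[
\alpha e(F)\le\alpha d(f+js)\le(1-2\beta)(1+3s/L)f\le f.\qedhere
\]
\end{itemize}
\end{proof}

\subsection{Completing the picture}

We now combine the two regimes. The point is that removing the cliques from a graph of maximum degree $\Delta$ lowers its $1$-density, which creates polynomial room.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Write $H\in\HH(n,\Delta)$ as the disjoint union of a $K_r$-free graph $H_0$ and $t$ copies of $K_r$. A subgraph of $H_0$ with $v$ vertices has at most $\binom v2$ edges if $v<r$, at most $\binom r2-1$ edges if $v=r$, and at most $\Delta v/2$ edges if $v>r$. In each case we get
\[
m_1(H_0)\le d_0:=\frac r2-\frac1{2r}.
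\]
Define $\eta>0$ by $1/d_0=2/r+3\eta$.

\emph{Part (a).} By Theorem \ref{thm:density}(b), whp $\G(n,p)$ contains every possible $H_0$. For $2\le j\le r$ and $C\ge1$ we have $n^jp^{\binom j2}\ge Cn$. By Lemma \ref{lem:janson}, a fixed set of $\eps n$ vertices therefore spans no $K_r$ with probability $\exp(-\Omega_{\eps,r}(Cn))$, which is at most $4^{-n}$ for large $C$. So whp every set of $\eps n$ vertices spans a copy of $K_r$. If $H$ has at most $(1-\eps)n$ vertices before padding, we embed $H_0$ and then add the cliques one at a time.

\emph{Part (c).} Choose $c>0$ with $(1-c)(2/r+2\eta)\ge2/r+\eta$. Expose $\G(n,p/2)$ and fix disjoint copies $Q_1,\dots,Q_{\lfloor n/r\rfloor}$ of $K_r$ in it. For each $t$ with $n-tr\ge n^{1-c}$, let $V_t$ be the set of vertices outside $Q_1,\dots,Q_t$. We have
\[
|V_t|^{-1/d_0+\eta}\le n^{-2/r-\eta}.
\]
By Theorem \ref{thm:density}(b), a random graph of density $n^{-2/r-\eta}$ on $V_t$ is $\HH(|V_t|,\Delta,d_0)$-universal with probability at least $1/2$. A second copy of $\G(n,p/2)$ contains the union of $n^\eta$ independent random graphs of this density. So whp it is universal on $V_t$ for all $t$ simultaneously. We embed the cliques of $H$ into $Q_1,\dots,Q_t$ and $H_0$ into $V_t$.

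\emph{Part (b).} If $tr\ge n/2$, use Lemma \ref{lem:cliques}. Otherwise $H_0$ has at least $n/2\ge n^{1-c}$ vertices, and part (c) applies.
\end{proof}

\section{Concluding remarks}

We have determined the order of the threshold for $\HH((1-\eps)n,\Delta)$-universality, and the threshold for $\HH(n,\Delta)$-universality up to a polylogarithmic factor. What remains of the conjecture of Ferber, Kronenberg and Luh is the case of a clique factor accompanied by a graph on fewer than $n^{1-c}$ vertices. To finish it, one would like to know that at density $Cp^*$ a clique factor survives the deletion of any suitably small subset of a prescribed set of vertices, subject to divisibility. Our argument for this loses the logarithms in Theorem \ref{thm:dom}.

It would therefore be interesting to know whether $\log^3N$ in Theorem \ref{thm:dom} can be replaced by $\log N$. Perfect matchings show that one logarithm is necessary. In our proof one factor counts the halvings of $\ell$. A second arises because each halving is split into about $\Lambda$ steps, so that we can afford to list the set $O$ explicitly. The third comes from the exponent $1/\Lambda$ in the definition of $\nu$.

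Finally, we do not know whether the factor $n^\eps$ in Theorem \ref{thm:density}(b) can be made polylogarithmic, as it is in part (a). With our approach this would require sheltering the exceptional vertices inside pieces whose size grows with $n$.

\end{document}
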